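\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{exa}{Example}[section]
\newtheorem{NB}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\hol}{\mathfrak{hol}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\cyc}{\mathop{\mathfrak{S}}}
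\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}

\begin{document}
\title[Closed torsion and symmetric holonomy]{Closed skew torsion and the holonomy groups of symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Holonomy; closed skew-symmetric torsion; symmetric space; $\Sp(3)$ structure; $F_4$ structure; loop algebra; spectral curve.}

\begin{abstract}
Let $G$ be the isotropy group of an irreducible compact symmetric space other than a sphere or a complex or quaternionic projective space, for instance $\Sp(3)$ in dimension $14$ or $F_4$ in dimension $26$. A Levi-Civita connection with holonomy $G$ is locally symmetric. We classify locally all metric connections with closed skew torsion and holonomy $G$. They correspond bijectively to conjugacy classes of certain isotropic subalgebras of a twisted loop algebra, and each of these comes from an algebraic curve of genus at most two. In rank at least two we also exhibit compact inhomogeneous examples with holonomy $G$.
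\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Take an irreducible, simply connected symmetric space of compact type different from $S^n$, $\C P^m$ and $\mathbb{H}P^m$. We say that its isotropy group $G\subset\SO(n)$ is \emph{of symmetric type}. By the theorem of Berger and Simons, completed for $\Spin(9)$ by Alekseevskii, a Riemannian manifold with holonomy $G$ is locally symmetric \cite{Be}, \cite{Si}, \cite{Al}. Up to scale there are just two local models.

To find new geometry with these groups one allows the connection to have skew torsion. Nurowski \cite{Nu} proposed this programme for the four spaces of Table \ref{tab}. Dimension $5$ was investigated in \cite{BN} and \cite{CF}, and dimension $14$ by Agricola, Friedrich and H\"oll \cite{AFH}, who also pointed to the unexplored case of $F_4$. The examples with skew torsion in these three papers are homogeneous. They leave open what replaces the Berger--Simons theorem: which manifolds carry a connection with skew torsion and holonomy $G$?

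\begin{table}[h]
\[
\begin{array}{|l||c|c|c|c|}\hline
\text{dimension}&5&8&14&26\\ \hline
\text{torsion free model}&\SU(3)/\SO(3)&\SU(3)&\SU(6)/\Sp(3)&E_6/F_4\\ \hline
\text{loop algebra}&A_2^{(2)}&A_2^{(1)}&A_5^{(2)}&E_6^{(2)}\\ \hline
\text{maximal genus}&1&2&1&1\\ \hline
\end{array}
\]
\caption{Four geometries of rank two and their spectral data}\label{tab}
\end{table}

The classifications known to us need a strong hypothesis on the torsion $T$. For parallel torsion, irreducible holonomy is understood through the work of Cleyton and Swann \cite{CS} and of Moroianu and Schwahn \cite{MS1}; see also \cite{MS2}, \cite{Ni}. Reggiani \cite{Re} assumes that the contractions of $T$ generate a proper subalgebra of $\mathfrak{so}(n)$. We assume only $dT=0$, the basic condition of generalized geometry and of two-dimensional $\sigma$-models. Reducible holonomy under this condition is studied in \cite{St}.

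Examples come from physics. We mention the dressing cosets of Klim\v{c}\'{\i}k and \v{S}evera \cite{KS} and the integrable deformations of symmetric spaces \cite{DMV}. Closest to our work is the construction by Costello and Yamazaki \cite{CY}, made rigorous by Derryberry \cite{De}, of a metric and a closed $3$-form on moduli spaces of bundles over a curve with a meromorphic differential. These constructions start from algebraic data. We prove a converse: the holonomy condition alone produces the loop algebra, the curve and the differential.

\subsection{Outline}
Section \ref{s:loop} introduces the twisted loop algebra $\LL$ of the symmetric space and a class of isotropic subalgebras, called admissible. In Section \ref{s:lax} we show that a connection with closed skew torsion and holonomy $G$ extends to an $\LL$-valued connection preserving a bundle of admissible subalgebras (Theorem \ref{t:lax}). The extension is built order by order. Since $dT=0$, each obstruction is a parallel section of a bundle of Lie algebra cohomology groups. These groups contain no $G$-invariant vector, so all obstructions vanish.

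The main result is Theorem \ref{t:main}: \emph{germs of metric connections with closed skew torsion and holonomy $G$ are in bijection with conjugacy classes of admissible subalgebras satisfying an explicit generation condition.} Every admissible subalgebra comes from a curve, of genus at most two for the adjoint representation and at most one otherwise (Theorem \ref{t:curve}). In the latter case the geometries are rational, trigonometric or elliptic, like the solutions of the classical Yang--Baxter equation \cite{BD}. We deduce that a connection with closed skew torsion and irreducible holonomy outside a list of eight families is analytic and determined by a finite jet (Corollary \ref{c:finite}).

Section \ref{s:ex} shows that the bounds on the genus are attained for every $G$. It also gives compact inhomogeneous examples with full holonomy in rank at least two, in particular for all groups of Table \ref{tab}, and infinitely many homotopy types for $\Sp(3)$. The classification itself is local. We do not decide which germs extend to compact manifolds, and we do not treat $dT\neq0$.

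\section{The loop algebra of a symmetric space}\label{s:loop}

\subsection{Basic set-up}
Let $G$ be of symmetric type. Write $\fl=\g\oplus V$ for the Cartan decomposition of the compact symmetric space, $\sigma$ for the involution and $\langle\,,\rangle$ for the negative Killing form of $\fl$. Thus $G\subset\SO(V)$ and $n=\dim V$. Either $\fl$ is simple or $\fl\cong\g\oplus\g$. As usual, we name $G$ without regard to finite centres.

A \emph{strong $G$ geometry} is a connected Riemannian manifold $(M^n,g)$ with a $G$ structure $P$ and a connection $\nabla=\nabla^g+\frac12T$ on $P$, where $T$ is a closed $3$-form. Its curvature is denoted by $R$. It has \emph{full holonomy} if its holonomy algebra is $\g$.

Put $\fl_j=\g$ for even $j$ and $\fl_j=V$ for odd $j$. The Lie algebra
\[
\LL:=\Big\{\sum_{j\geq j_0}a_jz^j\ :\ a_j\in\fl_j,\ j_0\in\mathbb{Z}\Big\}
\]
of formal Laurent series carries the nondegenerate invariant form
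\[
B(a,b):=\operatorname{Res}\,\langle a,b\rangle\,z\,dz=\sum_{i+j=-2}\langle a_i,b_j\rangle .
\]
The subalgebra $\p:=\LL_{\geq0}$ is isotropic, $\p^\perp=\LL_{\geq-1}$, and $\p^\perp/\p$ is the Euclidean space $V$.

\begin{dfn}
A subalgebra $\fk\subset\LL$ is \emph{admissible} if $B(\fk,\fk)=0$ and $\LL=\fk\oplus\p^\perp$. We then put
\[
\hol(\fk):=\{a_0\ :\ a\in\p\text{ lies in the Lie algebra generated by }\fk^\perp\}\subset\g .
\]
\end{dfn}

The group $\exp\LL_{\geq1}$ acts on admissible subalgebras by conjugation, and this action does not change $\hol(\fk)$.

Let $\n:=\LL_{\leq-1}$. Elements of $\n_i:=\fl_iz^{-i}$ are said to have \emph{weight} $i$, and we identify $V$ with $\n_1$. We write $C^k_d$ for the alternating $k$-cochains on $\n$ of total weight $d$, $\delta$ for the Chevalley--Eilenberg differential with trivial coefficients, and $H^k_d$ for the cohomology. The exclusion of spheres and projective spaces is needed for the second part of the next lemma.

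\begin{lem}\label{l:coh}
The cohomology of $\n$ has the following properties:
\begin{enumerate}
\item $H^1_d=0$ for $d\geq2$;
\item $H^2_d=0$ for $d\geq3$;
\item no $H^3_d$ contains a nonzero $\g$-invariant vector.
\end{enumerate}
\end{lem}
\begin{proof}
Since $[V,V]=\g$ and $[\g,V]=V$, the algebra $\n$ is generated by $\n_1$. This is (1).

By \cite[Ch.~8]{Ka}, $\n_\C$ is the nilradical of a standard parabolic subalgebra of an affine Kac--Moody algebra, and the weight counts the marked simple roots. For simple $\fl$, one marks a node with label $2$ or two nodes with label $1$ in an untwisted diagram, or a node with label $1$ in a diagram $X_N^{(2)}$. For $\fl\cong\g\oplus\g$, one marks the affine node of the untwisted diagram of $\g$. The theorem of Garland and Lepowsky \cite{GL} states that, up to duality, the $k$-th cohomology is the sum of the irreducible Levi modules with highest weights $w\rho-\rho$, where $w$ runs through the minimal coset representatives of length $k$.

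For $k=2$ we have $\rho-w\rho=(1-a_{ij})\alpha_i+\alpha_j$, where $(a_{ij})$ is the Cartan matrix and $i$ is marked. The weight exceeds $2$ only if two marked nodes are adjacent, or if $a_{ij}\leq-2$. The tables in \cite[\S4.8]{Ka} leave the following cases:
\begin{itemize}
\item two adjacent nodes of $A_m^{(1)}$, giving $\C P^m$;
\item the short neighbour of an end of $C_{m+1}^{(1)}$, giving $\mathbb{H}P^m$;
\item a short end of $B_m^{(1)}$ or $D_{m+1}^{(2)}$, or one node of $A_1^{(1)}$, giving spheres.
\end{itemize}
All of these were excluded, and (2) follows.

A $\g$-invariant vector would make $\rho-w\rho$ a multiple $c\delta_0$ of the null root. Now $|w\rho|^2=|\rho|^2$, $|\delta_0|^2=0$ and $(\rho,\delta_0)\neq0$ force $c=0$, hence $w=1$. This proves (3).
\end{proof}

\subsection{Coordinates and normal form}
Let $u=(u_d)_{d\geq3}$ with $u_d\in C^2_d$. Regard $u$ as a form on $\LL/\p\cong\n$ and define the skew map $\hat u:\LL\to\p^\perp$ by $B(\hat ua,b)=u(a,b)$. It satisfies $\hat u\p^\perp\subset\p$ and $\hat u\p=0$, and $\hat u_d$ raises the degree in $z$ by $d-2$. Set
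\[
\tilde a:=e^{\hat u}a\quad(a\in\n),\qquad \fk_u:=e^{\hat u}\LL_{\leq-2},\qquad\text{so that}\quad\fk_u^\perp=e^{\hat u}\n,\quad \LL=\fk_u^\perp\oplus\p .
\]
Every isotropic complement of $\p^\perp$ equals $\fk_u$ for exactly one $u$. Indeed, it is the graph of a map $\LL_{\leq-2}\to\n_1\oplus\p$. The form $u$ prescribes the first component and the skew part of the second, and isotropy determines the symmetric part. Note that for $X\in V$, the vector $\tilde X$ is the only element of $\fk_u^\perp$ in $Xz^{-1}+\p$.

Give the coordinates $u_d$ the \emph{order} $d-2$. All polynomials below are homogeneous for this grading, because $z\mapsto cz$ is an automorphism of $\LL$ that rescales $B$. We write $\equiv$ for equality modulo products of at least two coordinates. The $3$-cochain
\[
\Xi(a,b,c):=B([\tilde a,\tilde b],\tilde c)
\]
has linear part $\cyc u(a,[b,c])$, where $\cyc$ is the cyclic sum. Therefore
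\begin{equation}\label{e:Xi}
\Xi_d\equiv\delta u_d .
\end{equation}
The space $\fk_u$ is a subalgebra if and only if
\begin{equation}\label{e:sub}
\Xi(a,b,c)=0\qquad\text{for all }a,b\in\LL_{\leq-2},\ c\in\n .
\end{equation}

For $x\in\LL$ define $x\cdot u$ by $(1+\varepsilon\ad x)\fk_u=\fk_{u+\varepsilon\,x\cdot u}$, where $\varepsilon^2=0$. This is an action of $\LL$ by polynomial vector fields. Choose $G$-invariant complements $U_d$ of $\ker\delta$ in $C^2_d$. We call $u$ \emph{normal} if it lies in $U:=\prod_{d\geq3}U_d$.

\begin{lem}\label{l:normal}\leavevmode
\begin{enumerate}
\item Each $\fk_u$ is carried to a normal one by a unique element of $\exp\LL_{\geq1}$. This element depends polynomially on $u$.
\item For $X\in V$ there is a unique $\alpha_u(X)\in\tilde X+\LL_{\geq1}$ with $\alpha_u(X)\cdot u\in U$. It is polynomial in $u$, and $\alpha_0(X)=Xz^{-1}$.
\item If $x\in\LL_{\geq1}$ and $x\cdot u\in U$, then $x=0$.
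\end{enumerate}
\end{lem}
\begin{proof}
Let $x$ have degree $d-2\geq1$. Then $(x\cdot u)_e$ has order $e-d$, so it vanishes for $e<d$. For $e=d$ it is the constant $B(x,[\cdot,\cdot])=-\delta\big(B(x,\cdot)\big)$. By Lemma \ref{l:coh}, this maps $\fl_{d-2}z^{d-2}$ isomorphically onto $\ker\delta\subset C^2_d$. All three claims follow by induction on $d$. For the value of $\alpha_0$, note that $\ad(Xz^{-1})$ preserves $\fk_0$.
\end{proof}

\section{Lax pairs}\label{s:lax}

\subsection{Definition and general properties}
Let $\nabla$ be any connection on a $G$ structure $P\to M$. We use the same letter for a $G$-module and its associated bundle. Thus $\n_1=TM$.

\begin{dfn}
A \emph{Lax pair} for $\nabla$ consists of a bundle $\cK\subset\LL$ of admissible subalgebras, with smooth coordinates $u$, and an $\LL$-valued $1$-form $\alpha$, such that
\begin{enumerate}
\item[(L1)] $D:=\nabla+\ad\alpha$ preserves $\cK$;
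\item[(L2)] the curvature $F:=R+d^\nabla\alpha+\frac12[\alpha,\alpha]$ takes values in $\cK$;
\item[(L3)] $\alpha(X)-\tilde X\in\LL_{\geq1}$ for all $X\in TM$.
\end{enumerate}
\end{dfn}

Sections of $\exp\LL_{\geq1}$ act on the Lax pairs of $\nabla$ by gauge transformations. By Lemma \ref{l:normal}, each gauge class contains exactly one normal pair.

\begin{prop}\label{p:lax}
A connection with a Lax pair has the following properties:
\begin{enumerate}
\item Its torsion is the $3$-form $T=-\Xi_3$, and $dT=0$.
\item Its curvature is given by $\langle R(X,Y),A\rangle=\Xi_4(X,Y,Az^{-2})$ for $A\in\g$.
\item Its infinitesimal holonomy algebra at $x$ is $\hol(\cK_x)$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\tilde\theta(X):=\tilde X$, $Q:=\frac12[\tilde\theta,\tilde\theta]$ and $\nabla':=D-\ad\tilde\theta$. By (L3), the curvature $F'$ of $\nabla'$ lies in $\p$ and has constant term $R$. Likewise $S:=d^{\nabla'}\tilde\theta$ lies in $\p^\perp$, and its coefficient of $z^{-1}$ is the torsion. We have
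\[
S=F-F'-Q .
\]
Since $D$ preserves $\cK^\perp$, the form $d^D\tilde\theta=S+2Q$ lies in $\cK^\perp$. Hence
\begin{equation}\label{e:Q}
Q-F'\in\cK^\perp,\qquad Q-F\in\p^\perp .
\end{equation}
Pairing $S(X,Y)$ with $\tilde Z\in\cK^\perp\cap\p^\perp$ gives $T=-\Xi_3$. Pairing $Q-F'$ with $e^{\hat u}(Az^{-2})$ gives (2). From $T=-\frac13B(Q\wedge\tilde\theta)$ we obtain
\[
dT=-B(Q\wedge S)=-B(Q\wedge F)+B(Q\wedge F')+B(Q\wedge Q).
\]
The last term vanishes by the Jacobi identity. By \eqref{e:Q}, both $B(Q\wedge F)$ and $B(Q\wedge F')$ equal $B(F\wedge F')$. Thus $dT=0$.

For (3), let $\cS_j$ be the $C^\infty(M)$-module spanned by brackets of at most $j$ sections of $\cK^\perp=\cK\oplus\tilde\theta(TM)$. Both $D$ and $\ad\cK$ preserve $\cK^\perp$, and hence $\cS_j$. Therefore
\[
\cS_{j+1}=\cS_j+[\tilde\theta(TM),\cS_j]=\cS_j+\nabla'\cS_j .
\]
By \eqref{e:Q}, $\cS_2$ is spanned by $\cK^\perp$ and the $F'(X,Y)$. So $\cS_{j+2}$ is spanned by $\cK^\perp$ and the $\nabla'$-derivatives of the $F'(X,Y)$ up to order $j$. These derivatives lie in $\p$, and their constant terms are the $\nabla$-derivatives of the $R(X,Y)$. Since $\cK^\perp\cap\p=0$, the claim follows.
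\end{proof}

\begin{NB}
The name has the following reason. Let $\phi:\R^2\to M$ be a map, $X=\partial_1\phi$ and $Y=\partial_2\phi$. The commutator $[D_X,\nabla'_Y]$ is the adjoint action of
\[
F'(X,Y)-\nabla'_Y\tilde X=(F'-Q)(X,Y)-D_Y\tilde X .
\]
This element lies in $\p^\perp\cap\cK^\perp$, so it equals $-\tilde\theta(\nabla_YX)$. The $\sigma$-model equation $\nabla_YX=0$ is thus a zero curvature equation with formal spectral parameter $z$.
\end{NB}

\subsection{Existence}

\begin{thm}\label{t:lax}
Every strong $G$ geometry with full holonomy admits a Lax pair.
\end{thm}

The proof is a normalization in the spirit of Tanaka \cite{Ta}, carried out in a Courant algebroid. The idea of enlarging $TM\oplus T^*M$ by an isotropic gauge algebra and its dual also underlies dressing cosets \cite{KS} and generalized Cartan geometry \cite{HOS}.

\begin{proof}
\emph{Step 1: the Courant algebroid.} Let $E=TM\oplus T^*M$, with $(X+\xi\,|\,Y+\eta)=\frac12(\xi(Y)+\eta(X))$. The elements $X^\pm:=X\pm X^\flat$ span orthogonal subbundles $E_\pm$. Give $\cE:=E\oplus\LL$ the sum of this pairing and $-B$, and let $\pi:\cE\to TM$ and $\lambda:\cE\to\LL$ be the projections. Define a bracket by
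\begin{equation}\label{e:br}
\begin{split}
([e_1,e_2]\,|\,e_3)={}&(\nabla_{\pi e_1}e_2-\nabla_{\pi e_2}e_1\,|\,e_3)+(\nabla_{\pi e_3}e_1\,|\,e_2)+\Theta(e_1,e_2,e_3)\\
&-\cyc B\big(R(\pi e_1,\pi e_2),\lambda e_3\big)-B([\lambda e_1,\lambda e_2],\lambda e_3).
\end{split}
\end{equation}
Here $\Theta(e_1,e_2,e_3)=\frac12T(\pi e_1,\pi e_2,\pi e_3)-\frac12\cyc(T_{\pi e_1}e_2\,|\,e_3)$, where the skew endomorphism $T_X=T(X,\cdot)$ acts naturally on $E$ and by zero on $\LL$. On $E$, the first line of \eqref{e:br} is the Dorfman bracket twisted by $T$. One reads off
\begin{equation}\label{e:Bismut}
\Theta(E_-,E_+,E_+)=0,
\end{equation}
which is Hitchin's formula $([Y^-,X^+]\,|\,Z^+)=g(\nabla_YX,Z)$ \cite{Hi}, and
\begin{equation}\label{e:Atiyah}
\lambda[e_1,e_2]=\nabla_{\pi e_1}\lambda e_2-\nabla_{\pi e_2}\lambda e_1+R(\pi e_1,\pi e_2)+[\lambda e_1,\lambda e_2].
\end{equation}

Formula \eqref{e:br} is the standard bracket of a transitive Courant algebroid \cite[\S2]{CSX}. Its integrability condition equates $dT$ with a multiple of $B(R\wedge R)$. Both forms vanish here, the second because $\g\subset\p$ is isotropic. The verification of the axioms is formal and does not use finite rank. So $\pi$ preserves brackets, and
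\begin{gather*}
[e_1,[e_2,e_3]]=[[e_1,e_2],e_3]+[e_2,[e_1,e_3]],\\
\pi e_3\,(e_1|e_2)=([e_3,e_1]\,|\,e_2)+(e_1\,|\,[e_3,e_2])=([e_1,e_2]+[e_2,e_1]\,|\,e_3).
\end{gather*}

\emph{Step 2: isotropic subbundles.} Embed $\n$ isotropically in $\cE$ by $jX=X^++Xz^{-1}$ on $\n_1$ and $ja=a$ in higher weights. The isotropic bundle
\[
\n^*:=\{X^+-Xz^{-1}:X\in TM\}\oplus\p
\]
is the full dual of $j\n$ under the pairing, and $\cE=j\n\oplus E_-\oplus\n^*$. Let $v=(v_d)_{d\geq3}$ and $\psi=(\psi_d)_{d\geq3}$ be sections of $C^2_d$ and $\mathrm{Hom}(\n_d,E_-)$; we set $v_2=\psi_1=\psi_2=0$. For $a\in\n$ and $y\in E_-$ put
\[
\iota a:=ja+\psi a+v(a,\cdot)-\tfrac12(\psi a\,|\,\psi\,\cdot),\qquad \hat y:=y-(y\,|\,\psi\,\cdot).
\]
Then $\iota\n$ is isotropic and orthogonal to $\hat E_-$, and $\cE=\iota\n\oplus\hat E_-\oplus\n^*$. We write $e_\n\in\n$ for the first component of $e\in\cE$; it is the same in both decompositions. The expressions
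\[
N(a,b,c):=([\iota a,\iota b]\,|\,\iota c),\qquad W_y(a,b):=([\iota a,\iota b]\,|\,\hat y)
\]
are tensorial, and alternating in their arguments from $\n$. The bundle $\iota\n$ is closed under the bracket exactly when $N=0$ and $W=0$. We shall achieve this by induction on the weight.

\emph{Step 3: leading terms.} We claim that $W_2=0$ and that for $d\geq3$
\begin{equation}\label{e:lead}
\begin{split}
N_d&=\delta v_d+(\text{terms in }v_e,\psi_e\text{ with }e<d),\\
W_{y,d}&=\delta(\psi_d\,|\,y)+(\text{terms in }v_d\text{ and in }v_e,\psi_e\text{ with }e<d),
\end{split}
\end{equation}
where the unspecified terms may contain derivatives, $T$ and $R$.

For $X\in\n_1$ we have $\iota X\in X^++Xz^{-1}+\p$, and $\hat y\in y+\LL_{\geq1}$. With \eqref{e:Bismut}, this makes every term of \eqref{e:br} vanish on $(\iota X,\iota Z,\hat y)$. Hence $W_2=0$.

For \eqref{e:lead}, use sections $a,b,c,y$ that are parallel at the given point. If $a,b$ have weights $i,k$, then the $E$-component of $\iota a$ involves only $\psi_i$ and $v_{i+1}$. The function $(\nabla\iota a\,|\,\iota b)$ involves only $\psi_i,\psi_k,v_{i+k}$, and $(\nabla\iota a\,|\,\hat y)$ only $\psi_i$. Moreover $B(R,\lambda\iota a)=B(R,a)$ and $B(R,\lambda\hat y)=0$. So all terms of \eqref{e:br} but the last are of the unspecified kind.

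In the last term, $v_e$ and the weight $e$ part of $(\psi|\psi)$ raise the degree in $z$ by $e-2$, and $\psi_e$ contributes to $\lambda\hat y$ in degree $e-2$. These positive contributions must add up to $d-2$. Hence no unknown of weight greater than $d$ occurs, and those of weight $d$ occur only in $\cyc v_d(c,[a,b])$ and $-(y\,|\,\psi_d[a,b])$ respectively. This proves \eqref{e:lead}.

We also need, for homogeneous sections $a,b$ and $Y=\pi y$,
\begin{equation}\label{e:top}
[\iota a,\iota b]_\n=[a,b]+\text{lower weights},\qquad
[\hat y,\iota a]_\n=\nabla_Ya+\text{lower weights}.
\end{equation}
The components of weight at least $2$ are given by \eqref{e:Atiyah}. It remains to check the second formula for $a=X\in\n_1$. There \eqref{e:br} and \eqref{e:Bismut} give $\big([\hat y,\iota X]\,|\,\frac12(Z^+-Zz^{-1})\big)=g(\nabla_YX,Z)$, as required.

\emph{Step 4: Bianchi identities.} Suppose that $N_e=0$ and $W_e=0$ for all $e<d$. We claim
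\begin{equation}\label{e:Bianchi}
\delta N_d=0,\qquad \nabla_YN_d=\delta W_{y,d}\quad(Y=\pi y).
\end{equation}
Since $\iota\n$ is isotropic, the Courant axioms give, for every section $e$,
\begin{equation}\label{e:Jac}
\cyc_{a,b,c}\big([\iota c,[\iota a,\iota b]]\,|\,e\big)=\pi e\big(N(a,b,c)\big).
\end{equation}
If the weights of $a$ and $b$ add up to less than $d$, then $W(a,b)=0$, and so
\[
[\iota a,\iota b]=\iota\big([\iota a,\iota b]_\n\big)+\xi,\qquad\xi:=N(a,b,\cdot)\in\n^* .
\]

First take $e=\iota c'$, with $a,b,c,c'$ of total weight $d$. The right side of \eqref{e:Jac} vanishes. Also $\xi(c')=0$, so $([\iota c,\xi]\,|\,\iota c')=-\xi([\iota c,\iota c']_\n)$. By \eqref{e:top} and the induction hypothesis, \eqref{e:Jac} becomes
\[
\cyc_{a,b,c}\big(N_d(c,[a,b],c')-N_d(a,b,[c,c'])\big)=0 .
\]
This is $\delta N_d=0$.

Next take $e=\hat y$, with $a,b,c$ of total weight $d$. As $\hat y$ is orthogonal to $\xi$ and $\iota c$, we have $([\iota c,\xi]\,|\,\hat y)=\xi([\hat y,\iota c]_\n)$. Now \eqref{e:Jac} becomes
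\[
\cyc_{a,b,c}\big(W_{y,d}(c,[a,b])+N_d(a,b,\nabla_Yc)\big)=Y\big(N_d(a,b,c)\big),
\]
which is the second identity in \eqref{e:Bianchi}.

\emph{Step 5: the induction.} Let $d\geq3$, and suppose that the unknowns of weight less than $d$ have been chosen so that $N_e=0$ and $W_e=0$ for $e<d$. Set the others to zero for the moment. By \eqref{e:Bianchi}, $N_d$ defines a \emph{parallel} section of the bundle $H^3_d$. The holonomy is full, so this section vanishes by Lemma \ref{l:coh}(3). By \eqref{e:lead} we can choose $v_d$ such that $N_d=0$. Then \eqref{e:Bianchi} gives $\delta W_d=0$. Since $H^2_d=0$, we can choose $\psi_d$ such that $W_d=0$. By \eqref{e:lead}, neither choice disturbs the equations solved before. In the limit, $\iota\n$ is closed under the bracket.

\emph{Step 6: the Lax pair.} Put $\alpha(X):=\lambda\iota X$ and $\cK:=\lambda(\iota\n\cap\ker\pi)$. We have $\pi\iota X=X$. Hence $\cK$ consists of the elements $\lambda(\iota a-\iota\pi\iota a)\in a+\p^\perp$ with $a\in\LL_{\leq-2}$, and it is a complement of $\p^\perp$. It is isotropic because $\iota\n$ and $T^*M$ are. By \eqref{e:Atiyah}, closedness of $\iota\n$ implies that $\cK$ is a bundle of subalgebras satisfying (L1) and (L2).

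Finally let $a\in\n_2$. Since $\psi_2=0$, the element $\iota a-\iota\pi\iota a$ has no $E$-component. It is orthogonal to $\iota X$, so $B(\tilde a,\alpha(X))=0=B(\tilde a,\tilde X)$. Therefore $\alpha(X)-\tilde X\in\p$ has no constant term. This is (L3).
\end{proof}

\section{The classification}\label{s:class}

\subsection{Geometries and admissible subalgebras}
Let $\cR$ be the ring of polynomials on $U$ modulo the equations \eqref{e:sub}. Its real points are the normal admissible subalgebras.

\begin{lem}\label{l:finite}\leavevmode
\begin{enumerate}
\item The ring $\cR$ is generated by $u_3,\dots,u_6$, and by $u_3,u_4,u_5$ if $\g$ is semisimple.
\item A normal Lax pair satisfies $\alpha=\alpha_u$, and $u_d$ is a universal polynomial in $T$ and the $\nabla^kR$ with $k\leq d-4$.
\end{enumerate}
\end{lem}
\begin{proof}
Since $\delta$ is injective on $U_d$, formula \eqref{e:Xi} expresses $u_d$ through $\Xi_d$ and the $u_e$ with $e<d$. By \eqref{e:sub}, the only components of $\Xi_d$ in $\cR$ are the $\Xi(X,Y,c)$ with $X,Y\in\n_1$ and $c\in\n_{d-2}$.

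(1) By \eqref{e:Xi}, $\delta\Xi\equiv0$. Evaluate this on $(X,Y,a,b)$ with $a,b\in\LL_{\leq-2}$. Five of the six terms vanish by \eqref{e:sub}, leaving $\Xi(X,Y,[a,b])\equiv0$. Now $\n_i=[\n_2,\n_{i-2}]$ for odd $i\geq5$, and $\n_i=[\n_3,\n_{i-3}]$ for even $i\geq6$. So for $d\geq7$, $u_d$ is a polynomial in coordinates of lower order. If $\g$ is semisimple, then $\n_4=[\n_2,\n_2]$ and the same holds for $d=6$.

(2) Condition (L1) reads $\nabla_Xu=-\alpha(X)\cdot u$. The left side lies in $U$, so $\alpha=\alpha_u$ by (L3) and Lemma \ref{l:normal}. Transport $D$ from $\cK^\perp$ to $\n$ by $e^{\hat u}$. It becomes $\nabla_X+\ad(Xz^{-1})$ plus polynomials in $u$ without constant term, and it preserves $\Xi$. For $X,Y,Z\in\n_1$ and $c\in\LL_{\leq-2}$ we obtain from \eqref{e:sub}
\[
(\nabla_X\Xi)(Y,Z,c)\equiv\Xi(Y,Z,[X,c]).
\]
For $d\geq4$, this expresses $\Xi_{d+1}$ through $\nabla\Xi_d$ and $u_3,\dots,u_d$. By Proposition \ref{p:lax}, $\Xi_3$ and $\Xi_4$ are given by $T$ and $R$. In particular $\nabla T$, a polynomial of order $2$ in $u$, is a polynomial in $T$ and $R$. The claim follows by induction.
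\end{proof}

A \emph{framed germ} is the germ of a strong $G$ geometry at a point $x$, together with a frame in $P_x$. The frame identifies $\cK_x$ with a subalgebra of $\LL$.

\begin{thm}\label{t:main}
Let $G\subset\SO(n)$ be of symmetric type. The metric connections with closed skew torsion and holonomy $G$ have the following properties:
\begin{enumerate}
\item Each admits a Lax pair, unique up to gauge transformations.
\item Each is real analytic, and its germ at a point is determined by the values of $T,R,\nabla R,\nabla^2R$ there. If $G$ is semisimple, $\nabla^2R$ is not needed.
\item The assignment $\nabla\mapsto\cK_x$ is a bijection
\[
\left\{\begin{array}{c}\text{framed germs with full}\\ \text{holonomy, up to isomorphism}\end{array}\right\}
\longleftrightarrow
\left\{\begin{array}{c}\text{admissible }\fk\subset\LL\\ \text{with }\hol(\fk)=\g\end{array}\right\}\Big/\exp\LL_{\geq1}.
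\]
\end{enumerate}
Moreover, every admissible $\fk$ arises from an analytic strong $G$ geometry with holonomy algebra $\hol(\fk)$.
\end{thm}
\begin{proof}
Statement (1) follows from Theorem \ref{t:lax} and Lemma \ref{l:finite}(2).

Let $\theta$ and $\omega$ be the tautological form and the connection form on $P$, and put $\cA:=\omega+\alpha_u(\theta)$. A normal Lax pair satisfies
\begin{equation}\label{e:str}
du=-\cA\cdot u,\qquad F:=d\cA+\tfrac12[\cA,\cA]\ \in\ \fk_u\oplus\LL_{\geq1}.
\end{equation}
Because $\LL=\fk_u\oplus\alpha_u(V)\oplus\g\oplus\LL_{\geq1}$, these conditions express $du$, $d\theta$ and $d\omega$ in the coframe $(\theta,\omega)$, with coefficients in $\cR$.

We show that these structure equations are formally integrable. The action of $\LL$ preserves the ideal of \eqref{e:sub}, since automorphisms carry subalgebras to subalgebras over any ring of coefficients. Also $\cA\cdot u$ is tangent to $U$. Hence \eqref{e:str} \emph{defines} an odd derivation $d$ of the algebra $\cR\otimes\Lambda(V\oplus\g)^*$. The Lie algebra action gives
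\[
d^2u=-F\cdot u .
\]
The $\fk_u$-component of $F$ acts trivially on $u$, as $\fk_u$ is a subalgebra. Since $d^2u$ takes values in $U$, Lemma \ref{l:normal}(3) shows that the $\LL_{\geq1}$-component of $F$ vanishes. So $F\in\fk_u$ and $d^2u=0$. It follows that
\[
d^2\omega+\alpha_u(d^2\theta)=d^2\cA=dF+[\cA,F].
\]
The left side lies in $\p^\perp$. The right side lies in $\fk_u$, because $d+\ad\cA$ preserves $\fk_u$. Both therefore vanish, and $d^2=0$.

By Lemma \ref{l:finite}(1), the real points of $\cR$ form an algebraic subset of $U_3\oplus\dots\oplus U_6$. The coefficients of $du$ extend to polynomial vector fields preserving the defining ideal. Their orbits in this subset are analytic manifolds \cite{Su}, and a connected solution of \eqref{e:str} takes values in one orbit. On each orbit we apply Cartan's realization theorem \cite[Appendix]{Br}. It states that analytic structure equations with $d^2=0$ have an analytic solution, with $(\theta,\omega)$ a coframe, through any given value of $u$, and that two smooth solutions with a common value of $u$ are locally isomorphic.

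Uniqueness, together with Lemma \ref{l:finite}, gives (2) and the injectivity in (3). For an analytic connection the holonomy algebra equals the infinitesimal one \cite[II.10]{KN}. By Proposition \ref{p:lax} it is $\hol(\cK_x)$.

Conversely, let $\fk$ be admissible. We may assume that it is normal. Take a solution through this value and restrict it to an $n$-dimensional submanifold through the base point on which $\theta$ is a coframe. There $\theta$ defines a $G$ structure, $\omega$ a connection, and $(\fk_u,\alpha_u)$ a Lax pair. By Proposition \ref{p:lax}, this is a strong $G$ geometry with holonomy algebra $\hol(\fk)$.
\end{proof}

The groups of symmetric type are the essential case of the next statement.

\begin{cor}\label{c:finite}
Consider a metric connection with closed skew torsion whose restricted holonomy group is irreducible and different from
\[
\SO(n),\ \U(m),\ \SU(m),\ \Sp(m),\ \Sp(m)\U(1),\ \Sp(m)\Sp(1),\ G_2,\ \Spin(7)
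\]
in their standard representations from Berger's list. Then it is real analytic, and it is locally determined by $T,R,\nabla R,\nabla^2R$ at one point.
\end{cor}
\begin{proof}
Let $\mathfrak{h}$ be the holonomy algebra and $b:\R^n\otimes\mathfrak{h}\to\Lambda^3\R^n$ the cyclic sum. If $\ker b\neq0$, then $\mathfrak{h}$ is a Riemannian holonomy algebra or $\mathfrak{sp}(m)\oplus\mathfrak{u}(1)$, by \cite{Le} and \cite[proof of Thm 1]{Ga}. It is then of symmetric type, and Theorem \ref{t:main} applies on the universal cover.

Suppose $\ker b=0$. For $dT=0$, the curvature $R^-$ of the connection with torsion $-T$ is the transpose of $R$ \cite{GS}. The first Bianchi identity of $R^-$ then reads $\nabla_XT=b(R(X,\cdot))$. Write $T=T_0+b(\Phi)$ with $T_0\perp\operatorname{im}b$. We get $(\nabla_X\Phi)(Y)=R(X,Y)$. Hence $(\nabla^2_{Z,X}\Phi)(Y)=(\nabla_ZR)(X,Y)$ is skew in $X,Y$, and so it is determined by its skew part in $Z,X$. By the Ricci identity, that part is a polynomial in $T$ and $R$. The structure equations of the holonomy bundle thus close on $(T,R)$, and we conclude as above.
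\end{proof}

\subsection{The spectral curve}
If $\fl$ is simple, put $w=z^2$ and $N=\dim\fl>n$. If $\fl\cong\g\oplus\g$, identify $\LL$ with $\g((z))$ and put $w=z$ and $N=n$. In both cases $\LL_\C$ is an absolutely simple Lie algebra of dimension $N$ over $\K:=\C((w))$. Up to a constant factor, $B(a,b)=\operatorname{Res}\kappa(a,b)\,z\,dz$, where $\kappa$ is its Killing form. We attach a curve to $\fk$ through its ring of multipliers. For subalgebras of $\g((z))$ this method is known from the theory of the Yang--Baxter equation; see \cite{Ab} and the references there.

\begin{thm}\label{t:curve}
Let $\fk$ be admissible and $O:=\{f\in\K:f\fk_\C\subset\fk_\C\}$.
\begin{enumerate}
\item $O$ is the ring of an affine curve with normalization $C\setminus\{q\}$, where $C$ is a compact Riemann surface and $w$ is a formal coordinate at $q$. The $O$-module $\fk_\C$ is finitely generated of rank $N$.
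\item The form $z\,dz$ is the expansion at $q$ of a meromorphic differential $\varpi$ on $C$.
\item If $\fl$ is simple, $\varpi$ has no zeros. So $(C,\varpi)$ is $(\C P^1,dx)$, $(\C P^1,c\,dx/x)$, or an elliptic curve with a holomorphic differential.
\item If $\fl\cong\g\oplus\g$, then $\varpi$ has at most two zeros, and $C$ has genus at most two.
\end{enumerate}
For a strong $G$ geometry with full holonomy, $(C,q,\varpi)$ does not depend on the point of $M$.
\end{thm}
\begin{proof}
We drop the subscript $\C$.

(1) The algebra $\fk$ spans $\LL$ over $\K$. By Burnside's theorem, the unital $\C$-algebra $A$ generated by $\ad\fk$ spans $\mathrm{End}_\K\LL$. Hence $A$ is a prime ring with a polynomial identity, and its centre lies in $O$. Let $\F$ be the quotient field of the centre. By the theorem of Posner and Rowen \cite[\S1.7]{Ro}, $\F A$ is central simple over $\F$. So $\K\otimes_\F\F A\to\mathrm{End}_\K\LL$ is injective, and therefore $\K\otimes_\F\F\fk\to\LL$ is bijective. This shows that $\dim_\F\F\fk=N$ and $O\subset\F$.

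As $\fk$ has infinite dimension, $O$ contains a nonconstant $f$. No nonzero element of $O$ vanishes at $w=0$, since $\fk\cap\p^\perp=0$. Thus $f$ has a pole, of order $m$ say. Let $r$ be the greatest common divisor of all pole orders in $O$. Counting leading terms, we find that $O$ and $\fk$ are free $\C[f]$-modules of ranks $m/r$ and $mN$. Comparison with $\dim_\F\F\fk=N$ gives $r=1$. So $\F$ is the function field of a compact Riemann surface $C$, and $\K$ is its completion at a point $q$. The function $f$ has degree $m$, so $q$ is its only pole. The normalization $\tilde O$ of $O$ is therefore the ring of regular functions on $C\setminus\{q\}$.

(2) The elements of $\kappa(\fk,\fk)$ are traces of endomorphisms of a finite $O$-module, so they lie in $\tilde O$. They span a nonzero $O$-module, which contains a nonzero ideal $\tilde O(-\Delta)$ of $\tilde O$. By isotropy, $z\,dz$ annihilates this ideal under the residue pairing at $q$. By Serre duality, the annihilator consists of the expansions of the differentials with poles bounded by $\Delta$ on $C\setminus\{q\}$.

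(3), (4) Let $Z$ and $\Pi$ be the divisors of zeros and poles of $\varpi$ on $C\setminus\{q\}$. The module $\bar\fk:=\tilde O\fk$ is locally free of rank $N$. By the residue theorem, $\bar\fk(Z-\Pi)\subset\fk^\perp$. Since $Z$ and $\Pi$ are disjoint, $\bar\fk(Z-\Pi)$ maps onto $\bar\fk(Z)/\bar\fk$. As $\fk\subset\bar\fk$, we obtain
\[
N\deg Z\leq\dim\fk^\perp/\fk=n .
\]
If $\fl$ is simple, then $Z=0$, and $\varpi=\frac12dw$ does not vanish at $q$. Otherwise $\deg Z\leq1$, and $\varpi=w\,dw$ has a simple zero at $q$. The claims follow from the degree of the canonical divisor.

Finally, for fixed $f$ the condition $f\fk_u\subset\fk_u$ defines an ideal of $\cR\otimes\C$. This ideal is preserved by the action of $\LL$, which is $\K$-linear. By \eqref{e:str}, the condition holds on all of $P$ once it holds at one point.
\end{proof}

We spell out the result for the geometry of \cite{AFH}, in the notation used there.

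\begin{cor}
Consider an $\Sp(3)$ structure on a $14$-manifold whose characteristic connection has closed torsion and full holonomy. It is locally determined by $T,R,\nabla R$ at one point, and its spectral curve is rational or elliptic. The $V^{84}$-component of its torsion vanishes.
\end{cor}
\begin{proof}
Only the last claim is new. It holds because $T=-\delta u_3$, and $C^2_3\cong V^{14}\otimes\mathfrak{sp}(3)=V^{14}\oplus V^{21}\oplus V^{70}\oplus V^{189}$.
\end{proof}

\section{The geometry of some examples}\label{s:ex}

\subsection{The symmetric spaces}
Let $c\in\R$ and $t=z^{-1}(1+cz^2)^{1/2}$. Since $z^{-2}=t^2-c$, the space $\fk=z^{-2}\bigoplus_{j\geq0}\fl_jt^j$ is an admissible subalgebra, and $\tilde X=Xz^{-2}t^{-1}$. Proposition \ref{p:lax} gives $T=0$ and $R(X,Y)=-c[X,Y]$ at the base point. The $G$-invariant pair $\cK=\fk$, $\alpha(X)=Xt$ is a Lax pair for the Levi-Civita connection of the symmetric space with this curvature, because $F(X,Y)=(t^2-c)[X,Y]$. So the two Berger--Simons models appear for $c>0$ and $c<0$, with a rational spectral curve.

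\subsection{Geometries of maximal genus}
The following subalgebras are equivariant real versions of the data used in \cite{CY} and \cite{De}.

\begin{thm}
For every $G$ of symmetric type there is a strong $G$ geometry with full holonomy whose spectral curve has genus one if $\fl$ is simple, and genus two otherwise.
\end{thm}
\begin{proof}
Let $S$ be the genus two curve $y^2=(1-x^2)(4-x^2)(9-x^2)$. It carries the complex conjugation $\tau$ and the involution $\sigma(x,y)=(-x,y)$, which fixes $q=(0,6)$ and $q'=(0,-6)$. The differential $\varpi=x\,dx/y$ is real and $\sigma$-invariant, with divisor $q+q'$. Near $q$ we write $\varpi=z\,dz$, with $z$ real and odd under $\sigma$.

The quotient $S/\tau$ is a pair of pants. It consists of two annuli, exchanged by $\sigma$ and glued along an arc from $q$ to $q'$. A maximal torus acts on the symmetric space with finite principal isotropy. Hence there is an inner automorphism $h$ of $\fl$ with no nonzero fixed vector in $\g$. Take the flat bundle with fibre $\fl$ and monodromy $h$ on one annulus, and glue it along the arc to its mirror image by the involution of $\fl$. Pull back to $S$ and complexify. We get a unitary flat bundle $\mathcal{G}$ of Lie algebras to which $\sigma$ and $\tau$ lift. Let $\fk$ consist of the meromorphic sections that are invariant under both and have no pole outside $q$. Expansion in a flat frame at $q$ makes $\fk$ a subalgebra of $\LL$. It is isotropic by the residue theorem.

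Let $s$ be an invariant section of $\mathcal{G}(q)$. Since $q$ is not a Weierstrass point, the function $\langle s,s\rangle$ is constant. The residue of $s$ is therefore a real null vector, so it vanishes. Being holomorphic, $s$ is parallel. Its value at $q$ lies in $\g$ and is fixed by $h$, so $s=0$. Thus $\fk\cap\p^\perp=0$. The same argument applies to $\mathcal{G}(q')$. By Serre duality, the invariant part of $H^1(S,\mathcal{G}(q))$ vanishes, which means $\fk+\p^\perp=\LL$. So $\fk$ is admissible.

Consider now all invariant sections with poles only at $q$ and $q'$. Those with at most a simple pole at $q'$ lie in $\fk^\perp$. They generate the others, since $S\setminus\{q\}$ is affine and $\n$ is generated in weight one. As $S\setminus\{q'\}$ is affine too, there are such sections that are regular at $q$ with any given value in $\g$. Hence $\hol(\fk)=\g$, and Theorem \ref{t:main} provides the geometry.

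If $\fl$ is simple, $O$ contains the regular functions on the punctured elliptic curve $(S\setminus\{q\})/\sigma$. Otherwise $\fk_\C$ is the space of sections of one summand of $\mathcal{G}$, and $O$ contains the regular functions on $S\setminus\{q\}$. The genus of $C$ is thus at least one, respectively two, and Theorem \ref{t:curve} gives equality.
\end{proof}

\subsection{Compact examples}
We use two standard operations of string theory, the deformation of Lunin and Maldacena \cite{LM} and T-duality \cite{CG}. Both are isomorphisms of invariant sections of exact Courant algebroids. By Hitchin's formula they transport $\nabla$, and so they preserve a reduction of its holonomy.

\begin{thm}
Every compact, simply connected, irreducible symmetric space of rank at least two carries strong $G$ geometries $(g_\varepsilon,T_\varepsilon)$, converging to the symmetric one as $\varepsilon\to0$, with the following properties for small $\varepsilon\neq0$:
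\begin{enumerate}
\item The holonomy group is $G$.
\item The torsion vanishes at some point but not identically. In particular, $(g_\varepsilon,T_\varepsilon)$ is not locally homogeneous.
\end{enumerate}
\end{thm}
\begin{proof}
Choose linearly independent commuting $\xi_1,\xi_2\in V$ and regard them as Killing fields. The map
\[
\varphi(X+\beta):=X+\varepsilon\big(\beta(\xi_1)\xi_2-\beta(\xi_2)\xi_1\big)+\beta
\]
is orthogonal on $E$. It preserves the untwisted Dorfman bracket of sections $X+\beta$, $Y+\gamma$ that are invariant under $\xi_1$ and $\xi_2$. Indeed, put $\beta_a=\beta(\xi_a)$ and $\gamma_a=\gamma(\xi_a)$. The form part of the bracket changes by
\[
\varepsilon(\gamma_2d\beta_1-\gamma_1d\beta_2)+\varepsilon(\gamma_1d\beta_2-\gamma_2d\beta_1)=0 .
\]
The vector parts agree because $(\mathcal{L}_X\gamma-i_Yd\beta)(\xi_a)=X\gamma_a-Y\beta_a$.

The bundles $\varphi(E_\pm)$ are the graphs of $b_\varepsilon\pm g_\varepsilon$, with a metric $g_\varepsilon$ and a $2$-form $b_\varepsilon=-\varepsilon\,\xi_1^\flat\wedge\xi_2^\flat+O(\varepsilon^2)$. Hitchin's formula for this splitting defines the metric connection with torsion $T_\varepsilon=db_\varepsilon$. Transport the $G$ structure by the isometry $X\mapsto\pi\varphi(X^+)$. On the dense open set where $\xi_1,\xi_2$ are independent, there are local invariant $G$ frames. In these frames the new connection form has the same values as the old one, so it takes values in $\g$. By continuity, the new connection preserves the $G$ structure everywhere. For small $\varepsilon$ its curvature at the base point $o$ still spans $\g$. This proves (1).

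The geodesic symmetry at $o$ preserves $\xi_1\wedge\xi_2$, and hence $T_\varepsilon$. It acts as $-1$ on $T_oM$, so $T_\varepsilon(o)=0$. At $o$ we have $\nabla^g\xi_a=0$, and $\nabla^g_Xd(\xi_1^\flat\wedge\xi_2^\flat)$ is a nonzero multiple of
\[
[X,\xi_1]\wedge\xi_2-[X,\xi_2]\wedge\xi_1,\qquad\g\subset\Lambda^2V .
\]
Take a maximal abelian subspace of $V$ containing $\xi_1,\xi_2$, a restricted root $\mu$ with $\mu(\xi_1)\neq0$, and $X\neq0$ in its root space. Then $[X,\xi_a]=\mu(\xi_a)A$ with $A\neq0$. The expression becomes $A\wedge\eta$ with $\eta=\mu(\xi_1)\xi_2-\mu(\xi_2)\xi_1\neq0$. Since $\mu(\eta)=0$, we have $A\eta=0$, and so $A\wedge\eta\neq0$. Thus $T_\varepsilon\not\equiv0$ for small $\varepsilon\neq0$.
\end{proof}

For $\SO(3)$, $\Sp(3)$ and $F_4$ the characteristic connection is unique \cite[Thm 2.1]{AFH}. So the $G$ structures just obtained on $\SU(3)/\SO(3)$, $\SU(6)/\Sp(3)$ and $E_6/F_4$ are themselves not locally homogeneous. The last example shows that the manifold need not be a symmetric space either.

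\begin{exa}
\emph{Infinitely many homotopy types of compact $14$-manifolds carry a connection with closed skew torsion and holonomy $\Sp(3)$.}

The Bazaikin spaces $M^{13}$ are simply connected quotients of $\SU(6)/\Sp(3)$ by free isometric circle actions, and they represent infinitely many homotopy types \cite{Ba}, \cite{FZ}. Let $\xi$ generate the action and put $\eta=\xi^\flat/|\xi|^2$. The T-dual is $M^{13}\times S^1$, and the duality exchanges $\xi,\eta$ with $dt,\partial_t$ up to sign \cite{CG}. On invariant sections, the Levi-Civita connection has the form $\bar\nabla+\eta\otimes A$. Here $\bar\nabla$ is an $\Sp(3)$ connection over $M^{13}$ and $A$ is a section of its adjoint bundle. The image of $\xi^-$ projects to $\pm|\xi|^2\partial_t$. Hence the dual connection is $\bar\nabla+dt\otimes fA$ with $f=\pm|\xi|^{-2}$. The two curvatures are
\[
\bar R+d\eta\otimes A-\eta\wedge\bar\nabla A\qquad\text{and}\qquad\bar R-dt\wedge\bar\nabla(fA).
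\]
Their values span the same space modulo $A$, and the first spans $\mathfrak{sp}(3)$. The dual holonomy algebra thus has codimension at most one in $\mathfrak{sp}(3)$, and so it equals $\mathfrak{sp}(3)$.
\end{exa}

\begin{thebibliography}{DMV}
\bibitem[Ab]{Ab} R. Abedin, \emph{Geometrization of solutions of the generalized classical Yang--Baxter equation and a new proof of the Belavin--Drinfeld trichotomy}, arXiv:2107.10722.
\bibitem[AFH]{AFH} I. Agricola, Th. Friedrich, J. H\"oll, \emph{$\Sp(3)$ structures on $14$-dimensional manifolds}, arXiv:1210.3056.
\bibitem[Al]{Al} D. V. Alekseevskii, \emph{Riemannian spaces with exceptional holonomy groups}, Funct. Anal. Appl. 2 (1968).
\bibitem[Ba]{Ba} Ya. V. Bazaikin, \emph{On a certain family of closed $13$-dimensional Riemannian manifolds of positive curvature}, Siberian Math. J. 37 (1996).
\bibitem[BD]{BD} A. Belavin, V. Drinfeld, \emph{Solutions of the classical Yang--Baxter equation for simple Lie algebras}, Funct. Anal. Appl. 16 (1982).
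\bibitem[Be]{Be} M. Berger, \emph{Sur les groupes d'holonomie homog\`ene des vari\'et\'es \`a connexion affine et des vari\'et\'es riemanniennes}, Bull. Soc. Math. France 83 (1955).
\bibitem[BN]{BN} M. Bobie\'nski, P. Nurowski, \emph{Irreducible $\SO(3)$ geometry in dimension five}, J. Reine Angew. Math. 605 (2007).
\bibitem[Br]{Br} R. Bryant, \emph{Bochner--K\"ahler metrics}, J. Amer. Math. Soc. 14 (2001).
\bibitem[CG]{CG} G. Cavalcanti, M. Gualtieri, \emph{Generalized complex geometry and T-duality}, CRM Proc. Lecture Notes 50 (2010).
\bibitem[CSX]{CSX} Z. Chen, M. Sti\'enon, P. Xu, \emph{On regular Courant algebroids}, J. Symplectic Geom. 11 (2013).
\bibitem[CF]{CF} S. Chiossi, A. Fino, \emph{Nearly integrable $\SO(3)$ structures on $5$-dimensional Lie groups}, J. Lie Theory 17 (2007).
\bibitem[CS]{CS} R. Cleyton, A. Swann, \emph{Einstein metrics via intrinsic or parallel torsion}, Math. Z. 247 (2004).
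\bibitem[CY]{CY} K. Costello, M. Yamazaki, \emph{Gauge theory and integrability, III}, arXiv:1908.02289.
\bibitem[DMV]{DMV} F. Delduc, M. Magro, B. Vicedo, \emph{On classical $q$-deformations of integrable $\sigma$-models}, JHEP 11 (2013) 192.
\bibitem[De]{De} R. Derryberry, \emph{Lax formulation for harmonic maps to a moduli of bundles}, arXiv:2106.09781.
\bibitem[FZ]{FZ} L. Florit, W. Ziller, \emph{On the topology of positively curved Bazaikin spaces}, J. Eur. Math. Soc. 11 (2009).
\bibitem[Ga]{Ga} A. Galaev, \emph{One component of the curvature tensor of a Lorentzian manifold}, J. Geom. Phys. 60 (2010), arXiv:1001.4441.
\bibitem[GS]{GS} M. Garcia-Fernandez, J. Streets, \emph{Generalized Ricci flow}, Amer. Math. Soc., 2021.
\bibitem[GL]{GL} H. Garland, J. Lepowsky, \emph{Lie algebra homology and the Macdonald--Kac formulas}, Invent. Math. 34 (1976).
\bibitem[HOS]{HOS} F. Hassler, D. Osten, A. Swash, \emph{Gauged extended field theory and generalised Cartan geometry}, arXiv:2509.04595.
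\bibitem[Hi]{Hi} N. Hitchin, \emph{Brackets, forms and invariant functionals}, Asian J. Math. 10 (2006).
\bibitem[Ka]{Ka} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge Univ. Press, 1990.
\bibitem[KS]{KS} C. Klim\v{c}\'{\i}k, P. \v{S}evera, \emph{Dressing cosets}, Phys. Lett. B 381 (1996).
\bibitem[KN]{KN} S. Kobayashi, K. Nomizu, \emph{Foundations of differential geometry I}, Wiley, 1963.
\bibitem[Le]{Le} Th. Leistner, \emph{On the classification of Lorentzian holonomy groups}, J. Differential Geom. 76 (2007).
\bibitem[LM]{LM} O. Lunin, J. Maldacena, \emph{Deforming field theories with $\U(1)\times\U(1)$ global symmetry and their gravity duals}, JHEP 05 (2005) 033.
\bibitem[MS1]{MS1} A. Moroianu, P. Schwahn, \emph{Submersion constructions for geometries with parallel skew torsion}, arXiv:2409.14421.
\bibitem[MS2]{MS2} A. Moroianu, P. Schwahn, \emph{Geometries with parallel, skew-symmetric and closed torsion}, arXiv:2605.13227.
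\bibitem[Ni]{Ni} L. Ni, \emph{Hermitian connections and holonomy with parallel torsions}, arXiv:2611.28243.
\bibitem[Nu]{Nu} P. Nurowski, \emph{Distinguished dimensions for special Riemannian geometries}, J. Geom. Phys. 58 (2008).
\bibitem[Re]{Re} S. Reggiani, \emph{A Berger-type theorem for metric connections with skew-symmetric torsion}, arXiv:1111.5044.
\bibitem[Ro]{Ro} L. Rowen, \emph{Polynomial identities in ring theory}, Academic Press, 1980.
\bibitem[Si]{Si} J. Simons, \emph{On the transitivity of holonomy systems}, Ann. of Math. 76 (1962).
\bibitem[St]{St} L. Stecker, \emph{Reducible holonomy in closed torsion geometries}, arXiv:2602.01458.
\bibitem[Su]{Su} H. Sussmann, \emph{Orbits of families of vector fields and integrability of distributions}, Trans. Amer. Math. Soc. 180 (1973).
\bibitem[Ta]{Ta} N. Tanaka, \emph{On differential systems, graded Lie algebras and pseudo-groups}, J. Math. Kyoto Univ. 10 (1970).
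\end{thebibliography}
\end{document}
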